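# Sharp endpoint bounds for lacunary maximal functions on homogeneous groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Govindan Sheri, Hickman and Wright proved that lacunary maximal functions on homogeneous groups are bounded on $L^p$, $p>1$, under a curvature assumption. We show that the optimal endpoint under that assumption is weak type $L\log L$. For Korányi spheres, horizontal and tilted spheres, curved analytic hypersurfaces and moment curves, we improve this to weak type $L\log\log L$. We prove that this bound is optimal whenever the dilations are not isotropic. In particular, the maximal function and the Hilbert transform along the parabola are not of weak type $(1,1)$.

## 1. Introduction

Let $G$ be a homogeneous group. We identify it with $\mathbb R^n$ by exponential coordinates in which the dyadic dilations are
$$D_kx=(2^{k\lambda_1}x_1,\dots,2^{k\lambda_n}x_n),\qquad 0<\lambda_1\le\dots\le\lambda_n,\qquad Q=\sum_i\lambda_i .$$
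Thus $x^{-1}=-x$, and $\lambda_1<\lambda_n$ whenever $G$ is non-abelian. Let $\sigma$ be a finite positive measure with compact support. Let $\sigma_k$ and $\tilde\sigma$ be its images under $D_k$ and under inversion. Put
$$f*\sigma(x)=\int f(xy^{-1})\,d\sigma(y),\qquad Mf=\sup_{k\in\mathbb Z}|f*\sigma_k|.$$
The curvature assumption **(CA)** of [7] says that some alternating product $\sigma*\tilde\sigma*\sigma*\cdots$ has a density $h$ such that, for some $c>0$,
$$\|h(y^{-1}\cdot)-h\|_1+\|h(\cdot\, y^{-1})-h\|_1\lesssim |y|^c .$$
On the abelian group $\mathbb R^n$ this is equivalent to polynomial decay of $\hat\sigma$.

An operator $M$ is of *weak type $\Phi(L)$* if $|\{|Mf|>1\}|\le\int\Phi(C|f|)$ for some $C$ and all $f$. The names $L\log L$ and $L\log\log L$ refer to $\Phi(t)=t\log(e+t)$ and $\Phi(t)=t\log\log(e^e+t)$. To measure sharpness, set
$$W(H)=\sup\Big\{\frac{|\{Mf>1\}|}{\|f\|_1}: f\in C_c(G),\ 0\le f\le H,\ f\ne0\Big\}.$$
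If $\Phi$ is convex and $\Phi(0)=0$, weak type $\Phi(L)$ implies $W(H)\le\Phi(CH)/H$.

### Previous results

The main theorem of Govindan Sheri, Hickman and Wright [7] says that (CA) implies boundedness of $M$ on $L^p(G)$ for $1<p\le\infty$. Ghosh and Singh [6] proved weighted estimates. The endpoint results I know of all concern abelian groups.

* Local $L\log L$ estimates go back to Christ and Stein [3]. Hardy space estimates are due to Christ [2] and to Seeger and Wright [14].
* Seeger, Tao and Wright [13] proved weak type $L\log\log L$ for hypersurfaces whose Gaussian curvature does not vanish to infinite order. They allow nonisotropic dilations, and they cover the maximal function and the Hilbert transform along the parabola.
* Cladek and Krause [4] came closer to $L^1$ for the Euclidean sphere with isotropic dilations.
* Zhou [16] and Cen, Hong and Wu [1] recently showed that Fourier decay alone does not give weak type $(1,1)$; see also [5]. Their examples are specially constructed measures, not smooth surface measures.

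Weak type $(1,1)$ for the parabola and the moment curve is recorded as open in [12, §2].

### New results

**Theorem 1.** *If $\sigma$ satisfies (CA), then $M$ is of weak type $L\log L$. This is optimal: there is a probability measure on $\mathbb R$ satisfying (CA) for which $W(H)\approx\log H$ for all large $H$.*

Interpolation with $L^\infty$ recovers the theorem of [7]. Our proofs use only its case $p=2$.

For a submanifold of $G$ with local parametrisation $\gamma:U\to G$, $U\subset\mathbb R^d$, let $T_v$ be the differential of $w\mapsto\gamma(v+w)\gamma(v)^{-1}$ at $w=0$. Let $V_v\subset\mathbb R^n$ be its range. For a hypersurface, the *Gauss map* is the unit normal $\nu(v)$ to $V_v$.

**Theorem 2.** *Let $n\ge 2$. Let $\sigma\neq0$ be a smooth, nonnegative, compactly supported density on one of the following:*

* *(a) a connected analytic hypersurface, in any homogeneous group, whose Gauss map has a regular point. This includes every analytic boundary of a bounded convex domain, in particular the Korányi sphere;*
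* *(b) a horizontal or tilted sphere $\{(\omega,L\omega):|\omega|=1\}$ in the Heisenberg group $\mathbb H^\ell=\mathbb C^\ell\times\mathbb R$, $\ell\ge1$, with its usual dilations, where $L$ is a real linear functional;*
* *(c) a smooth curve in the abelian group $\mathbb R^n$ with $\gamma',\dots,\gamma^{(n)}$ linearly independent, the exponents $\lambda_i$ being arbitrary.*

*Then $M$ is of weak type $L\log\log L$.*

**Theorem 3.** *In every case of Theorem 2, if $\lambda_1<\lambda_n$, then $W(H)\approx\log\log H$ for all large $H$. Thus $M$ is not of weak type $\Phi(L)$ for any Young function $\Phi(t)=o(t\log\log t)$.*

**Corollary 4.** *Let $\Gamma(t)=(t,t^2,\dots,t^n)$, $n\ge2$, and*
$$M_\Gamma f(x)=\sup_{h>0}\frac1h\int_0^h|f(x-\Gamma(t))|\,dt,\qquad H_\Gamma f(x)=\mathrm{p.v.}\int f(x-\Gamma(t))\frac{dt}t .$$
*Then $M_\Gamma$ is of weak type $L\log\log L$. Neither operator is of weak type $\Phi(L)$ for any Young function $\Phi(t)=o(t\log\log t)$. In particular, neither is of weak type $(1,1)$. Moreover, some nonnegative $f\in L^1_{\rm loc}$ satisfies*
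$$\limsup_{h\to0^+}\frac1h\int_0^hf(x-\Gamma(t))\,dt=\infty\quad\text{for a.e. }x.$$

For abelian $G$, the upper bound in Theorem 1 is essentially classical, and Theorem 2(a) is contained in [13]. To my knowledge the remaining assertions are new. I do not decide weak type $(1,1)$ for the isotropic Euclidean sphere, nor $L\log\log L$ for arbitrary analytic submanifolds.

The exceptional set in §2 follows ideas of [2, 13]. Pairing a dimension bound with sharp smoothing is an idea of [14]. The planar set in §4 is a variant of Keich's form of the Perron tree [8].

## 2. An endpoint principle

Let $B_r$ be the closed Euclidean ball of radius $r$ about $0$, and write $f^y(x)=f(xy^{-1})$. Since the group law is smooth,
$$|x^{-1}y|\approx|yx^{-1}|\approx|x-y|\tag{2.1}$$
for $x,y$ in any fixed bounded set. Hence, in a bounded region, Euclidean balls of radius $r$ and the sets $xB_r$ can be covered by $O(1)$ of one another.

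Fix an integer $1\le d\le n$ and put $m=n-d$. Let $\mathcal F(\theta,H)$ be the class of integrable functions $f$ such that
$$0\le f\le H,\qquad \int_{xB_r}f\le r^n+\theta r^m\quad(x\in G,\ 0<r\le1).$$

**Proposition 5.** *Suppose that $\sigma$ satisfies (CA) and that its support can be covered by $O(r^{-d})$ balls of radius $r$ for $0<r\le1$. Let $p>1$, $\varepsilon>0$ and $H:(0,1]\to[1,\infty)$. Suppose that for each $\theta\in(0,1]$ there is a finite measure $\sigma^\theta$ with*
$$\|\sigma-\sigma^\theta\|\lesssim\theta^\varepsilon,\qquad \|(f-f^y)*\sigma^\theta\|_p^p\lesssim\theta^\varepsilon\|f\|_1\tag{2.2}$$
*for all $f\in\mathcal F(\theta,H(\theta))$ and $|y|\le\theta$. Then, with $\theta_s=2^{-s\lambda_1^2/\lambda_n}$, every $f$ satisfies*
$$|\{Mf>1\}|\lesssim\int|f|\,\big(1+\#\{s\in\mathbb N_0:H(\theta_s)<|f|\}\big).\tag{2.3}$$

*Proof.* By monotone convergence we may take $f$ nonnegative, bounded and integrable, and restrict the supremum to $k\ge k_0$.

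**Step 1: a stopping time.** A *$k$-box* is a set $xD_kB_r$ with $0<r\le1$. Its *cost* is $2^{kQ}r^m$. It is *heavy* for a function if the integral of that function over the box exceeds the cost.

Since $f$ is bounded and $m<n$, every box that is heavy for $f$ has $r\ge r_0$ for some $r_0>0$. So no $k$-box is heavy when $k$ is large. Start at such a $k$ with remainder $f$, and descend to $k_0$. At stage $k$, as long as some $k$-box is heavy for the current remainder, select it and set the remainder to zero on it. Each selection removes mass at least $2^{kQ}r_0^m$, so each stage ends.

Let $u_k$ be the remainder after stage $k$. Then $u_k$ increases with $k$, no $k$-box is heavy for $u_k$, and the selected boxes have total cost at most $\|f\|_1$.

Let $\Sigma=\bigcup_{k\le0}D_k\operatorname{supp}\sigma$. The sets in this union with $2^{k\lambda_1}\le r$ lie in $B_{Cr}$. Each of the others is covered by $O((2^{k\lambda_1}/r)^d)$ balls of radius $r$. Thus $\Sigma$ is covered by $O(r^{-d})$ such balls, and $|B_r\Sigma|\lesssim r^m$ by (2.1).

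Let $E$ be the union of the sets $xD_j(B_r\Sigma)$ over all selected boxes $xD_jB_r$. Then $|E|\lesssim\|f\|_1$. Since $f-u_k$ is carried by the boxes selected at stages $j\ge k$,
$$f*\sigma_k=u_k*\sigma_k\quad\text{outside }E.$$
Put $f_{k_0}=u_{k_0}$ and $f_j=u_j-u_{j-1}$ for $j>k_0$. Then $u_k=\sum_{j\le k}f_j$.

**Step 2: a gain at larger scales.** Let $s\ge0$ and $h=f_j\circ D_{j+s}$. We claim that
$$\int_{xB_r}h\lesssim r^n+\theta_sr^m\qquad(0<r\le1).\tag{2.4}$$
Since $f_j\le u_i$ for all $i\ge j$, we know that
$$\int_{zD_{-t}B_\rho}h\le2^{-tQ}\rho^m\qquad(z\in G,\ t=0,\dots,s,\ 0<\rho\le1).\tag{2.5}$$

Suppose $r\ge2^{-s\lambda_1}$. Then $O=D_{-s}B_1$ is a symmetric subset of $B_r$, and
$$\int_{xB_r}h\le\frac1{|O|}\int_{xB_rO}\Big(\int_{zO}h\Big)dz\lesssim|B_rO|\lesssim r^n .$$

Suppose $r<2^{-s\lambda_1}$. Take $t=\lfloor s\lambda_1/\lambda_n\rfloor$ and $\rho=2^{t\lambda_d}r\le 1$. The ellipsoid $D_tB_r$ lies in $B_1$. By (2.1) it is covered by $O(\prod_{i>d}2^{t(\lambda_i-\lambda_d)})$ sets $zB_\rho$. So (2.5) gives
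$$\int_{xB_r}h\lesssim2^{-t(\lambda_1+\dots+\lambda_d)}r^m\lesssim\theta_sr^m .$$
This proves (2.4).

**Step 3: the good function.** Let $\phi_j$ be the $L^1$-normalised indicator of $D_jB_1$, and let $g=\sum_jf_j*\phi_j$. For $i\le j$ we have $\phi_i*\phi_j\lesssim2^{-jQ}\mathbf 1_{D_j(B_1B_1)}$. No $j$-box is heavy for $u_j$, so $\sum_{i\le j}f_i*\phi_i*\phi_j\lesssim1$. Therefore
$$\|g\|_2^2\le2\sum_j\int f_j\cdot\sum_{i\le j}f_i*\phi_i*\phi_j\lesssim\|f\|_1 .$$
By the $L^2$ theorem of [7], $\|Mg\|_2^2\lesssim\|f\|_1$.

**Step 4: the remaining terms.** Put
$$f_{j,s}=f_j\mathbf 1_{\{f\le H(\theta_s)\}},\qquad b_{j,s}=f_{j,s}-f_{j,s}*\phi_j .$$
In $u_k*\sigma_k$, write $f_j=f_{j,s}*\phi_j+(f_j-f_{j,s})+b_{j,s}$ with $s=k-j$. This gives $u_k*\sigma_k\le Mg+F_1+F_2$, where
$$F_1=\sum_{j,s}\Big((f_j-f_{j,s})*\sigma_{j+s}+|b_{j,s}*(\sigma-\sigma^{\theta_s})_{j+s}|\Big),\qquad F_2=\sum_s\Big(\sum_j|b_{j,s}*\sigma^{\theta_s}_{j+s}|^p\Big)^{1/p}.$$
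By Young's inequality and the first part of (2.2), $\|F_1\|_1$ is bounded by the right side of (2.3).

By (2.4), a fixed multiple of $f_{j,s}\circ D_{j+s}$ lies in $\mathcal F(\theta_s,H(\theta_s))$. Also $\phi_{-s}$ is supported in $B_{\theta_s}$. Averaging (2.2) in $y$ against $\phi_{-s}$ and rescaling gives
$$\|b_{j,s}*\sigma^{\theta_s}_{j+s}\|_p^p\lesssim\theta_s^\varepsilon\|f_j\|_1 .$$
Hence $\|F_2\|_p^p\lesssim\|f\|_1$. Chebyshev's inequality finishes the proof. ∎

If $H(\theta)=\theta^{-a}$ with $a>0$, then (2.3) gives weak type $L\log L$. If $H(\theta)=\exp(\theta^{-a})$, it gives weak type $L\log\log L$.

## 3. Upper bounds

### 3.1. The upper bound in Theorem 1

We use the $T^*T$ iteration of [11, 7]. On $L^2(G)$ let $Af=f*\sigma$, $P=A^*A$ and $Uf=f-f^y$, where $|y|\le1$. By (CA) and Young's inequality, $\|P^NU\|\lesssim|y|^c$ for some power of two $N$. For every $a>0$,
$$\|P^{a/2}U\|^2=\|U^*P^aU\|\le2\|P^aU\|.$$
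Iterating gives $\|AU\|=\|P^{1/2}U\|\lesssim|y|^\varepsilon$ for some $\varepsilon>0$.

So if $0\le f\le\theta^{-\varepsilon}$ and $|y|\le\theta$, then $\|(f-f^y)*\sigma\|_2^2\lesssim\theta^\varepsilon\|f\|_1$. Apply Proposition 5 with $d=n$, $\sigma^\theta=\sigma$ and $H(\theta)=\theta^{-\varepsilon}$. ∎

### 3.2. Two criteria for (2.2)

Here $1\le d<n$, and sums over $r$ are dyadic.

**Lemma 6.** *Fix a compact set $Z\ni0$ that can be covered by $O(r^{1-n})$ balls of radius $r$ for $0<r\le1$. Let $\tau$ be a finite positive measure supported in a fixed bounded set. Suppose $\tau*\tilde\tau$ has a density $K$ that is $C^1$ outside $Z$, with*
$$|K(x)|+|x||\nabla K(x)|\le A|x|^{-m}\qquad(x\notin Z).$$
*Then, for $H=\exp(\theta^{-1/2})$, $f\in\mathcal F(\theta,H)$ and $|y|\le\theta$,*
$$\|(f-f^y)*\tau\|_2^2\lesssim A\rho\|f\|_1,\qquad\text{where }\rho=\theta^{1/(d(m+2))}.$$

*Proof.* The left side is at most $2\|f\|_1\|(f-f^y)*K\|_\infty$. Since $\|K\|_1\lesssim A$, we may assume that $\theta$ is small. Fix $x$ and write
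$$(f-f^y)*K(x)=\int\big(K(w)-K(y^{-1}w)\big)\,d\mu(w),$$
where $d\mu=f(xw^{-1})\,dw$, restricted to a fixed bounded set. By (2.1), every Euclidean ball of radius $r\lesssim1$ has $\mu$-measure $O(\min(Hr^n,r^n+\theta r^m))$.

Using dyadic annuli about $0$ and about $y$, the region $|w|\le\rho$ contributes at most a constant times
$$A\sum_{r\lesssim\rho}\min(Hr^d,r^d+\theta)\lesssim A\big(\rho+\theta\log(2H/\theta)\big)\lesssim A\rho .$$

Now let $|w|>\rho$. We have $|y^{-1}w-w|\le C\theta$. If $\operatorname{dist}(w,Z)>C\theta$, the integrand is $O(A\theta\rho^{-m-1})$. Otherwise it is $O(A\rho^{-m})$ almost everywhere. The $C\theta$-neighbourhood of $Z$ is covered by $O(r^{1-n})$ balls of radius $r=\theta^{1/d}$, each of $\mu$-measure $O(r^n)$. So the region $|w|>\rho$ contributes $O(A\theta^{1/d}\rho^{-m-1})=O(A\rho)$. ∎

**Lemma 7.** *Let $2\le q<\infty$. Suppose $g\mapsto g*\tilde\sigma$ maps $L^q_{\rm comp}$ continuously to the Euclidean Sobolev space $L^q_{d/q,\rm loc}$. Then (2.2) holds with $\sigma^\theta=\sigma$, $p=q'$ and $H(\theta)=\exp(\theta^{-1/(2q)})$.*

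*Proof.* Cover $G$ by sets $x_iB_1$ such that, for each fixed $C$, the sets $x_iB_C$ have bounded overlap. By left invariance we may then assume that $f$ is supported in $B_1$.

Let $b=f-f^y$. Let $\Delta_r$, $r\le1$, be the inhomogeneous Euclidean Littlewood–Paley operators at frequency $1/r$, with kernels $\psi_r$. By duality,
$$\|b*\sigma\|_p\lesssim\|b\|_{L^p_{-d/q}}\lesssim\sum_{r\le1}r^{d/q}\|\Delta_rb\|_p .$$
By (2.1), both $f$ and $f^y$ have mass $O(\min(Hr^n,r^n+\theta r^m))$ on balls of radius $r$. So
$$r^d\|\Delta_rb\|_\infty\lesssim\min(Hr^d,r^d+\theta).$$
Also $\Delta_rb(x)=\int f(z)(\psi_r(x-z)-\psi_r(x-zy))\,dz$ and $|zy-z|\lesssim\theta$. So
$$\|\Delta_rb\|_1\lesssim\min(1,\theta/r)\|f\|_1 .$$
We have $1/p\ge1/q$ and $(r^d+\theta)\min(1,\theta/r)\le2\theta$. Hölder's inequality therefore gives
$$\|b*\sigma\|_p\lesssim\sum_{r\le1}\min(Hr^d,\theta)^{1/q}\|f\|_1^{1/p}\lesssim\theta^{1/q}\log(2H/\theta)\|f\|_1^{1/p}\lesssim\theta^{1/(2q)}\|f\|_1^{1/p}.\qquad∎$$

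### 3.3. Proof of Theorem 2

Let $d$ be the dimension of the submanifold. In each case we check (CA), and we check (2.2) with $H(\theta)=\exp(\theta^{-a})$ for some $a>0$.

**Case (a).** Here $m=1$. To prove (2.2) we may work in one analytic chart. The function
$$\kappa(v)=\det\big(\langle\partial_i\nu(v),T_ve_j\rangle\big)_{i,j\le d}$$
is analytic and vanishes exactly where the Gauss map is singular. Since the hypersurface is connected, $\kappa\not\equiv0$. The standard sublevel estimate for analytic functions gives $|\{|\kappa|\le\eta\}|\lesssim\eta^c$ on compact sets.

Let $\eta$ be small. Split the density smoothly into $O(\eta^{-2d})$ nonnegative pieces $a(v)\,dv$, with supports of diameter $O(\eta^2)$ and $|\partial^\alpha a|\lesssim\eta^{-2|\alpha|}$. Discard the pieces whose supports meet $\{|\kappa|\le\eta\}$. Their total mass is $O(\eta^c)$.

Let $\tau=\gamma_*(a\,dv)$ be a remaining piece. Choose a smooth $\chi$ supported in $\{1/2\le|w|\le2\}$ with $\sum_r\chi(w/r)=1$ for $w\neq0$. Let $k_r$ be the image of $a(v+rw)a(v)\chi(w)\,dv\,dw$ under
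$$\Psi_r(v,w)=r^{-1}\big[\gamma(v+rw)\gamma(v)^{-1}\big],$$
where $r^{-1}$ acts by scalar multiplication. Only $r\lesssim\eta^2$ occur.

The map $\Psi_r$ is smooth in $(r,v,w)$ up to $r=0$, and $\Psi_0(v,w)=T_vw$. The $w$-derivatives of $\Psi_0$ form a uniformly nondegenerate basis of $V_v$. The normal components of its $v$-derivatives are $-\langle\partial_i\nu,T_vw\rangle$, and these form a vector of length $\gtrsim|\kappa(v)|\ge\eta$. So $d\Psi_0$ is surjective with least singular value $\gtrsim\eta$. Since $r\lesssim\eta^2$, the same holds for $d\Psi_r$.

Integrate by parts $n+2$ times along the vector fields $d\Psi_r^{\mathsf T}(d\Psi_r\,d\Psi_r^{\mathsf T})^{-1}e_i$. This gives $|\hat k_r(\xi)|\lesssim\eta^{-C}(1+|\xi|)^{-n-2}$. Thus $k_r$ is a function supported in a fixed ball, with $C^1$ norm $O(\eta^{-C})$.

The density of $\tau*\tilde\tau$ is $\sum_rr^{-1}k_r(x/r)$. So Lemma 6 applies with $Z=\{0\}$ and $A\lesssim\eta^{-C}$. Let $\eta$ be a sufficiently small positive power of $\theta$, and let $\sigma^\theta$ be the sum of the remaining pieces. The triangle inequality gives (2.2) for small $\theta$. For the other $\theta$, take $\sigma^\theta=0$.

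Let $S$ denote the hypersurface. Since $\Psi_r$ is somewhere a submersion, $SS^{-1}$ has interior. Ricci and Stein [11, Corollary 2.3] (see [7, §3.2]) proved that if a product of connected analytic submanifolds has interior, then the convolution of $C_c^\infty$ densities on them has an $L^1$-Hölder density. This gives (CA).

Finally, suppose $S$ bounds a bounded convex domain and has Euclidean normal $\mathbf n(x)$. Let $J_x$ be the differential at $0$ of right translation by $x$. The Gauss map is the normalisation of $J_x^{\mathsf T}\mathbf n(x)$. The homotopy $J_{tx}^{\mathsf T}\mathbf n(x)$, $0\le t\le1$, shows that it has degree one. So it is onto, and it has a regular point by Sard's theorem.

**Case (b).** The group law is $(z,t)(z',t')=(z+z',t+t'+\frac12\operatorname{Im}\bar z\cdot z')$, and $m=2$. The automorphism $(z,t)\mapsto(z,t+Lz)$ preserves (CA) and the hypotheses of Lemmas 6 and 7. By this and by domination, it suffices to check these hypotheses for the uniform measure $\sigma$ on the horizontal sphere. It satisfies (CA) by [7, §3.4].

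Let $\ell\ge2$. The measure $\sigma*\tilde\sigma$ is the law of $(z,t)=(\omega-\omega',-\frac12\operatorname{Im}\zeta)$, where $\omega,\omega'$ are independent and uniform and $\zeta=\bar\omega\cdot\omega'$. This law is unitarily invariant in $z$. Moreover $|z|^2=2-2\operatorname{Re}\zeta$, and $\zeta$ has density $c(1-|\zeta|^2)^{\ell-2}$ on the unit disc. Hence
$$K(z,t)=\frac{c'}{|z|^2}\Big(1-\frac{|z|^2}4-\frac{4t^2}{|z|^2}\Big)^{\ell-2}\mathbf 1_\Omega,\qquad\Omega=\{4t^2<|z|^2-|z|^4/4\}.$$
On $\Omega$ we have $|t|\le|z|/2$, so the bounds in Lemma 6 hold outside $Z=\partial\Omega$. This set is the image of $S^{2\ell-1}\times S^1$ under the smooth map $(\omega,\beta)\mapsto(2\omega\sin\beta,\sin\beta\cos\beta)$. So it has the required covering property, and Lemma 6 gives (2.2).

Let $\ell=1$. Pramanik and Seeger [10, Theorem 1.1 and §4.3.1] proved that convolution on $\mathbb H^1$ with a smooth density on a curve of nonvanishing curvature in $\mathbb C\times\{0\}$ maps $L^q_{\rm comp}$ to $L^q_{1/q,\rm loc}$ for $4<q<\infty$. Apply Lemma 7.

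**Case (c).** Van der Corput's lemma gives Fourier decay, hence (CA). Ko, Lee and Oh [9] proved that convolution with a $C_c^\infty$ density on such a curve maps $L^q(\mathbb R^n)$ to $L^q_{1/q}(\mathbb R^n)$ for $2(n-1)<q<\infty$. Apply Lemma 7. ∎

## 4. Lower bounds

### 4.1. A general obstruction

**Proposition 8.** *Suppose $\sigma\ge c\,\gamma_*(dv)$, where $c>0$ and $\gamma:U\to G$ is a smooth embedding of an open set $U\subset\mathbb R^d$, $1\le d<n$. Suppose that for some partition $\{1,\dots,n\}=I\sqcup J$ with $\#J=d$,*
$$V_v=\Big\{x:\ x_a=\sum_{b\in J}A_{ab}(v)x_b\ \text{ for all }a\in I\Big\}.$$
*If $\nabla A_{ij}\not\equiv0$ for some $i\in I$ and $j\in J$ with $\lambda_i\ne\lambda_j$, then $W(H)\gtrsim\log\log H$ for large $H$.*

The idea is as follows. If $f$ has very small support, then $f*\sigma_k$ is described by the projections of $f$ along the planes $D_kV_v$. These planes move with $k$. We build one function whose projections are compressed by just the right factor for $N$ values of $k$ at once.

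*Proof.* **Step 0: normalisation.** Shrink $U$ so that $\gamma$, $A_{ij}$ and $\nabla A_{ij}$ do not vanish. Solving the $i$th equation for $x_j$ exchanges the roles of $i$ and $j$, and replaces $A_{ij}$ by $1/A_{ij}$. So we may assume $\beta:=\lambda_j-\lambda_i>0$. After changing the sign of a coordinate, we may assume $A_{ij}>0$.

Since $\mathbb R^I\oplus V_v=\mathbb R^n$, we can choose a small closed ball $U_0\subset U$ with two properties:

* The map $(u,v)\mapsto u\cdot\gamma(v)$, $u\in\mathbb R^I$, is a diffeomorphism near $\{0\}\times U_0$, with values in a compact set $K_0$ that does not contain $0$.
* The image of Lebesgue measure on $U_0$ under $A_{ij}$ has bounded density, supported in an interval $[a_0,a_1]\subset(0,\infty)$.

Put $m=\#I$, $Q_J=\sum_{b\in J}\lambda_b$, $\mu=Q_J-\beta>0$ and $\alpha=\beta/\mu$. Let $N$ be large, and set
$$K=\lceil2^{2N\mu}\rceil,\qquad\eta=2^{-K},\qquad\Lambda=2^{N\lambda_n},\qquad t_q=q^{-\alpha}.$$
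Constants below do not depend on $N$ or $k$.

**Step 1: the test function.** Take independent random variables $\epsilon_1,\dots,\epsilon_K,\xi_1,\dots,\xi_n$. Each $\epsilon_q$ is uniform on $\{0,1\}$, and each $\xi_a$ has a fixed smooth density supported in $[-1,1]$. Put
$$P=\sum_{q=1}^K\epsilon_q2^{-q}t_q,\qquad P'=\sum_{q=1}^K\epsilon_q2^{-q}.$$
Define a random vector $Y\in\mathbb R^n$ by
$$Y_i=P+\eta\xi_i,\qquad Y_j=P'+\eta\xi_j,$$
$$Y_a=\Lambda\xi_a\quad(a\in I\setminus\{i\}),\qquad Y_b=\eta\xi_b\quad(b\in J\setminus\{j\}).$$
Its density $F$ is smooth and supported in $B_{C\Lambda}$, and $\|F\|_{C^1}\lesssim\eta^{-n-1}$.

Let $N/2\le k\le N$ and $v\in U_0$. The projection $X$ of $Y$ onto $\mathbb R^I$ along $D_kV_v$ is given by
$$X_a=Y_a-\sum_{b\in J}2^{k(\lambda_a-\lambda_b)}A_{ab}(v)Y_b .$$
Let $\rho_{k,v}$ be the density of $X$. Write
$$R=2^{k\mu},\qquad h=2^{-kQ_J}=R^{-\alpha-1},\qquad t=R^{-\alpha}A_{ij}(v).$$
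Then $|X|\lesssim\Lambda$, and
$$X_i=(P-tP')+\eta\xi_i+\zeta,\tag{4.1}$$
where $\zeta=O(\eta\Lambda)$ and the three terms are independent.

**Step 2: the projections have small support.** Let $q=\lceil t^{-1/\alpha}\rceil\approx R$. Then $q\le K/2$ for large $N$. For $q'>q$, the mean value theorem gives $|t_{q'}-t|\lesssim(1+q'-q)h$. Hence
$$P-tP'=\sum_{q'\le q}\epsilon_{q'}2^{-q'}(t_{q'}-t)+O(2^{-q}h).$$
The sum takes at most $2^q$ values, and $\eta\Lambda\le2^{-q}h$ for large $N$. So $X_i$ lies in a union of intervals of total length $O(h)$. Therefore
$$|\operatorname{supp}\rho_{k,v}|\lesssim\Lambda^{m-1}h.\tag{4.2}$$

**Step 3: a matching $L^2$ bound.** We claim that
$$\int_{U_0}\|\rho_{k,v}\|_2^2\,dv\lesssim\Lambda^{1-m}h^{-1}.\tag{4.3}$$

Let $\varrho$ be the density of $X_i$. Integrating first in the variables $\xi_a$, $a\in I\setminus\{i\}$, gives $\rho_{k,v}(u)\lesssim\Lambda^{1-m}\varrho(u_i)$. Hence $\|\rho_{k,v}\|_2^2\lesssim\Lambda^{1-m}\|\varrho\|_2^2$.

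Let $e_q=\epsilon_q-\epsilon_q'$, where $(\epsilon'_q)$ is an independent copy of $(\epsilon_q)$. Put $\Delta=\sum_q e_q2^{-q}t_q$ and $\Delta'=\sum_q e_q2^{-q}$. By (4.1),
$$\|\varrho\|_2^2\lesssim\eta^{-1}\,\mathbb P(|\Delta-t\Delta'|\le2\eta).$$
As $v$ ranges over $U_0$, the parameter $t$ has density $O(R^\alpha)$ on $\mathcal I=[a_0R^{-\alpha},a_1R^{-\alpha}]$. So (4.3) follows from
$$\eta^{-1}\,\mathbb E\,\big|\{t\in\mathcal I:|\Delta-t\Delta'|\le2\eta\}\big|\lesssim R.\tag{4.4}$$

The event that all $e_q$ vanish has probability $\eta$, so it contributes $O(1)$ to (4.4). Otherwise let $q$ be the first index with $e_q\ne0$. By symmetry we may take $e_q=1$. Let $z\ge0$ be the length of the run of entries $-1$ immediately after it. A given pair $(q,z)$ has probability $O(2^{-q}4^{-z})$. On that event,
$$\Delta'=2^{-K}+\sum_{q<q'\le K}(1+e_{q'})2^{-q'}\ge2^{-q-z-1}.$$
The set in (4.4) then has length $O(\eta2^{q+z})$. So the pair $(q,z)$ contributes $O(2^{-z})$.

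There are $O(R)$ indices with $t_q\ge\frac12a_0R^{-\alpha}$, and together they contribute $O(R)$.

For every other index, $q\gtrsim R$, and $t-t_q\gtrsim R^{-\alpha}$ for $t\in\mathcal I$. Also
$$|\Delta-t_q\Delta'|\le\sum_{q'>q}2^{-q'}|t_{q'}-t_q|\lesssim2^{-q}q^{-\alpha-1}.$$
So the set in (4.4) is empty unless $2^{-z}\lesssim R^\alpha(q^{-\alpha-1}+2^{q-K})$. These indices therefore contribute at most a constant times
$$\sum_{R\lesssim q\le K}\min\big(1,\ R^\alpha q^{-\alpha-1}+R^\alpha2^{q-K}\big)\lesssim1+\log R .$$
This proves (4.4), and hence (4.3).

Now let
$$\Omega_k=\{(u,v)\in\mathbb R^I\times U_0:\rho_{k,v}(u)\ge c_1\Lambda^{1-m}h^{-1}\}.$$
If $c_1>0$ is small, (4.2) gives $\iint_{\Omega_k}\rho_{k,v}(u)\,du\,dv\ge|U_0|/2$. By Cauchy–Schwarz and (4.3),
$$|\Omega_k|\gtrsim\Lambda^{m-1}h.\tag{4.5}$$

**Step 4: return to the group.** Let $\delta=\eta^{n+2}$ and $f(x)=\delta^{-n}F(x/\delta)$. Here and below, $\delta$ acts by scalar multiplication. Then $\|f\|_1=1$. For $(u,v)\in\Omega_k$ we have $|u|\lesssim\Lambda$. Consider the point
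$$x=(\delta u)\cdot D_k\gamma(v)=D_k\big[(\delta D_{-k}u)\cdot\gamma(v)\big].\tag{4.6}$$

For bounded $w$, we have $\gamma(v)\gamma(v-\delta w)^{-1}=\delta T_vw+O(\delta^2)$. Near $0$ the group law is addition up to quadratic terms. Hence
$$\delta^{-1}\big[x\cdot (D_k\gamma(v-\delta w))^{-1}\big]=u+D_kT_vw+O(\delta\Lambda^2).$$
The $J$-coordinates of $u+D_kT_vw$ are a linear function of $w$, with determinant $\approx h^{-1}$ in absolute value and with bounded inverse. The $J$-coordinates are bounded on $\operatorname{supp}F$. So, for a large constant $C$,
$$\int_{|w|\le C}F(u+D_kT_vw)\,dw\approx h\,\rho_{k,v}(u)\gtrsim\Lambda^{1-m}.$$
Restrict the integral defining $f*\sigma_k(x)$ to the parameters $v-\delta w$ with $|w|\le C$. For large $N$ we obtain
$$\delta^m\,f*\sigma_k(x)\ge c_2\Lambda^{1-m}-O(\delta\Lambda^2\eta^{-n-1})>\tfrac12c_2\Lambda^{1-m}.$$
Thus $Mf>\Theta:=\frac12c_2\delta^{-m}\Lambda^{1-m}$ on the image of $\Omega_k$ under (4.6).

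The map (4.6) is injective, with Jacobian $\approx\delta^mh^{-1}$. By (4.5), the image has measure $\gtrsim1/\Theta$. It lies in $D_kK_0$, and the sets $D_kK_0$ have bounded overlap. Summing over $N/2\le k\le N$ gives
$$|\{Mf>\Theta\}|\gtrsim N/\Theta .$$

Finally, $0\le f/\Theta\le2^{CK}$. So $W(2^{CK})\gtrsim N\approx\log K$. Since $W$ is nondecreasing and $N$ is any large integer, the proposition follows. ∎

### 4.2. Proof of Theorem 3

The upper bound is Theorem 2. For the lower bound we check the hypothesis of Proposition 8 on an open piece where the density is bounded below.

**(a)** By analyticity, regular points of the Gauss map are dense. Near such a point, $\nu$ is an open map. So on some open piece $\nu_1\ne0$, and with $I=\{1\}$ the entry $A_{1n}=-\nu_n/\nu_1$ is not locally constant.

**(b)** At the point $(\omega,L\omega)$,
$$V=\{(z,t):\operatorname{Re}\bar\omega\cdot z=0,\ \ t=\tfrac12\operatorname{Im}\bar\omega\cdot z+Lz\}.$$
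Work where $\operatorname{Re}\omega_1\ne0$, and let $I$ consist of the coordinates $\operatorname{Re}z_1$ and $t$. The coefficient of $\operatorname{Im}z_1$ in the equation for $t$ is
$$\frac{\frac12|\omega_1|^2+L(\mathrm i\,\omega_1,0,\dots,0)}{\operatorname{Re}\omega_1}.$$
It is not locally constant, because $|\omega_1|^2$ does not agree with a real linear function of $\omega_1$ on any open subset of the sphere. The coordinates $\operatorname{Im}z_1$ and $t$ have exponents $1$ and $2$.

**(c)** No arc of the curve lies in a hyperplane. So $\gamma_n'\ne0$ on some arc, and with $J=\{n\}$ the entry $A_{1n}=\gamma_1'/\gamma_n'$ is not constant there. ∎

### 4.3. Proof of Corollary 4

Take $\lambda_i=i$ and $\sigma=\Gamma_*(\chi\,dt)$, where $\chi\in C_c^\infty((\frac12,4))$ and $\chi\ge\mathbf 1_{[1,2]}$. Then $M_\Gamma f\approx M|f|$ pointwise, so Theorems 2 and 3 apply to $M_\Gamma$.

The function $f$ in Step 4 is nonnegative and supported in $B_{1/2}$, and the points (4.6) satisfy $x_1\ge1$. At such points only $t>0$ contributes to $H_\Gamma f(x)$, so $H_\Gamma f(x)\gtrsim f*\sigma_k(x)$. The same lower bound therefore holds for $H_\Gamma$.

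After a dilation, each test function uses only scales $k\le0$, and its support and the level set we found lie in a small cube. So $\sup_{k\le0}|f*\sigma_k|$ is not of weak type $(1,1)$ on $\mathbb T^n$. Stein [15] proved that if the maximal operator of a sequence of bounded translation-invariant operators $A_k$ on $L^1(\mathbb T^n)$ is not of weak type $(1,1)$, then $\limsup|A_kf|=\infty$ almost everywhere for some $f\in L^1(\mathbb T^n)$. The periodic extension of $|f|$ proves the last assertion. ∎

### 4.4. Sharpness in Theorem 1

We use a Cantor measure with separated digits, as in [1], but with quantitative control of the gaps.

For each large integer $N$ there is an $N^{-3}$-separated set $X_N\subset[0,1]$ of $N$ points such that
$$\Big|\frac1N\sum_{x\in X_N}e^{-2\pi \mathrm ix\xi}\Big|\lesssim N^{-1/3}\qquad(N\le|\xi|\le N^6).$$
To see this, choose $N$ independent uniform points. Separation fails with probability at most $1/N$. The exponential average has expectation $O(1/N)$ and is $2\pi$-Lipschitz in $\xi$. Hoeffding's inequality on a $1/N$-net of frequencies gives the bound with probability tending to one.

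Let $N_l=2^{2^l}$. Let $\sigma$ be the law of $1+\sum_{l\ge l_0}N_l^{-4}x_l$, where $l_0$ is large and the $x_l$ are independent and uniform on $X_{N_l}$. It is supported in $[1,3/2]$. If $N_l^5\le|\xi|\le N_l^{10}=N_{l+1}^5$, the $l$th factor of $\hat\sigma(\xi)$ is $O(N_l^{-1/3})=O(|\xi|^{-1/30})$. So (CA) holds.

Fix $N=N_l$ and put $\delta=\frac12N^{-7}$. The tail of the series after any index $i$ lies in $[0,2N_i^{-8}]$. By considering the first differing digit, we see that the partial sum through index $l$ takes $P=\prod_{l_0\le i\le l}N_i\le N^2$ equally likely values $a$, and that these are $\delta$-separated.

Choose a continuous $f$ with $2P\mathbf 1_{[-\delta,\delta]}\le f\le2P\mathbf 1_{[-2\delta,2\delta]}$. If $1\le2^k\le N/4$, then $2^k$ times the tail lies in $[0,\delta]$. So $f*\sigma_k\ge2$ on each interval $2^ka+[0,\delta)$. These intervals are disjoint as $a$ and $k$ vary. Hence
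$$|\{Mf>1\}|\gtrsim P\delta\log N\gtrsim\|f\|_1\log N .$$
Thus $W(2N_l^2)\gtrsim\log N_l$. Since $N_{l+1}=N_l^2$ and $W$ is nondecreasing, $W(H)\gtrsim\log H$ for all large $H$. Together with §3.1, this proves Theorem 1. ∎
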